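\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fh}{\mathfrak{h}}
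\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\orb}{\mathrm{orb}}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gr}{Gr}

\title[Bad reduction and Langlands duality]{Bad reduction and Langlands duality for the cohomology of tame and wild character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we show that the generic character varieties, tame or wild, of Langlands dual semisimple groups have isomorphic orbifold cohomology in every degree and every weight. It follows that the associated crossed product $C^*$-algebras have rationally isomorphic $K$-theory. The proof matches the twisted sectors for one group with the vanishing cycles that appear when the character variety of the other is reduced modulo a bad prime.
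\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $G$ be a connected complex semisimple group, let $G^\vee$ be its Langlands dual and let $\Sigma$ be a punctured surface. We prove that the moduli spaces of $G$- and $G^\vee$-local systems on $\Sigma$, with generic formal monodromy and possibly with Stokes data at the punctures, have the same orbifold cohomology, degree by degree and weight by weight. In particular they have the same orbifold Betti numbers, and the same equivariant $K$-theory modulo torsion.

The prototype is the theorem of Niblo, Plymen and Wright \cite{NPW} that dual maximal tori $T$ and $T^\vee$ have rationally isomorphic $W$-equivariant $K$-theory. The quotient $T/W$ classifies semisimple local systems on a circle, so this is a duality in dimension one. Those authors ask how their duality, in which the Weyl group acts on the torus, is related to the $T$-duality of \cite{DvE,BN}, in which the torus acts on the group. For a surface both actions enter. The torus acts on a space of framed local systems, and its fixed loci are labelled by points $s\in T$. The Poincar\'e bundle splits the cohomology of each fixed locus into pieces labelled by points $\theta\in T^\vee$. We show that the piece labelled $(s,\theta)$ depends only on the position of this pair relative to the Weyl group, and that Langlands duality exchanges $s$ with $\theta$.

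Our theorem is a form of topological mirror symmetry. Hausel and Thaddeus \cite{HT} conjectured that the moduli spaces of $\mathrm{SL}_n$- and $\mathrm{PGL}_n$-Higgs bundles have equal stringy Hodge numbers. This was proved by Groechenig, Wyss and Ziegler \cite{GWZ1} and again by Maulik and Shen \cite{MS}. An analogue for character varieties was proposed by Hausel and Rodriguez-Villegas, see \cite{H}. For general groups, Thaddeus \cite{Th} treated the identity components of the moduli spaces in genus one (see also \cite{FGZ}), and \cite{GWZ2} compares stringy point counts of anisotropic Hitchin fibres. Points on generic tame character varieties are counted in \cite{KNWG,LS}. The cohomology of a character variety is not pure, however, so a point count determines only an alternating sum of its Hodge numbers, and does not determine its Betti numbers.

Su \cite{Su} has recently proved the $P=W$ conjecture for generic tame character varieties of connected reductive groups. Together with \cite{GWZ2} this suggests an approach to the tame case of our theorem through Higgs bundles, though one would also need $P=W$ for the disconnected centralisers which give the twisted sectors. Our proof uses neither Higgs bundles nor point counts, and it treats the tame and wild cases together.

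\bigskip

The method is visible for $\mathrm{SL}_2$ and the once-punctured torus. The character variety is the smooth cubic surface $x^2+y^2+z^2-xyz=c$. Modulo $2$ it acquires three nodes, and the three vanishing cycles account for the three twisted sectors of the mirror, which is the quotient of the surface by $(\Z/2)^2$. In general, let $\theta\in T^\vee$ have order a power of $p$. We show that the nearby cycles at $p$ of the corresponding Kummer sheaf form a constant sheaf on an iterated critical locus, and that this locus is the character variety of the endoscopic group of $\theta$. The endoscopic group need not be a subgroup of $G$ in characteristic $0$, but in characteristic $p$ it is one. A cell decomposition shows that nothing is lost at infinity.

Several of the ingredients come from elsewhere. The division of the argument into an endoscopic identity and a comparison of stable parts follows Ng\^o \cite{N} and \cite{GWZ2}, and the endoscopic identity has an analogue for Hecke categories due to Lusztig and Yun \cite{LY}. The cells are those of Deodhar \cite{De}, which Mellit \cite{Me} applied to $\mathrm{GL}_n$-character varieties. The use of inseparable isogenies to compare groups in characteristic $0$ goes back to Friedlander \cite{F}.

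We do not treat closed surfaces, ramified irregular types, or the case in which no puncture has regular formal monodromy. The isomorphisms we obtain are rational, and we do not claim that they are canonical.

\section{Statement of Results}

Fix a Borel subgroup $B=TU$ of $G$, and let $W$ be the Weyl group. Points of $G/B$ are called \emph{flags} and points of $G/U$ \emph{decorated flags}. If $h^{-1}h'\in U\nu U$ with $\nu\in N_G(T)$ we write $\pos(hU,h'U)=\nu$. The image of $\nu$ in $W$ is the \emph{relative position} of the underlying flags.

A \emph{loop word} is a sequence $\beta=(\sigma_1,\dots,\sigma_m)$ of simple reflections with product $1$, and $|\beta|=m$ is its length. Let $\cC(\beta)$ be the variety of tuples $(c,y_0,\dots,y_m)$, where $c\in G$, the flags $y_{l-1},y_l$ are in relative position $\sigma_l$, and $cy_0=y_m$. The \emph{formal monodromy} of such a tuple is
\[
\pos(\tilde y_0,\tilde y_1)\cdots\pos(\tilde y_{m-1},\tilde y_m)\pos(\tilde y_m,c\tilde y_0)\in T,
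\]
which does not depend on the decorations $\tilde y_l$. Let $\cC(\beta,t)$ be the subvariety with formal monodromy $t$. If $\beta$ is empty and $t$ has centraliser $T$, this is the conjugacy class of $t$, and we are in the \emph{tame} case. Non-empty words give the \emph{wild} case. For example, the $r$-th power of the full twist gives the Stokes data of a pole of order $r+1$ with regular semisimple leading term; see \cite{Bo,STZ}.

Let $\Sigma$ have genus $g$ and punctures $0,\dots,k$. Choose loop words $\beta_i$ and elements $t_i\in T$. We assume throughout that
\begin{equation}\label{star}
\text{$\beta_0$ is empty, or begins with a reduced word for the longest element.}
\end{equation}
Let $R_G\subset G^{2g}\times\prod_i\cC(\beta_i,t_i)$ be defined by
\begin{equation}\label{relation}
[a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_k\,c_0=1,
\end{equation}
and let $\cM_G=[R_G/G]$. The tuple $(t_i)$ is \emph{generic} if $\alpha(t_0)\ne1$ for every root $\alpha$, and $t_0\,w_1(t_1)\cdots w_k(t_k)\notin[L,L]$ for all $w_i\in W$ and all proper Levi subgroups $L\supset T$.

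For generic tuples $\cM_G$ is a smooth Deligne--Mumford stack. Its orbifold cohomology \cite{CR} is
\[
H^a_\orb(\cM_G)=\bigoplus_{\cN}H^{a-2m}(\cN,\Q)(-m),
\]
where $\cN$ runs over the components of the inertia stack and $2m=\dim\cM_G-\dim\cN$. We write $\Gr_{2j}$ for the graded piece of weight $2j$. The groups $G$ and $G^\vee$ have the same simple reflections, so the same loop words can be used for both.

\begin{theorem}\label{mirror}
Let $G$ be a connected complex semisimple group. Form $\cM_G$ and $\cM_{G^\vee}$ from the same surface, the same loop words, and any generic tuples in $T$ and $T^\vee$. Their orbifold cohomology groups are of Hodge--Tate type, and for all $a,j$
\[
\Gr_{2j}H^a_\orb(\cM_G)\cong\Gr_{2j}H^a_\orb(\cM_{G^\vee}).
\]
\end{theorem}

\begin{corollary}\label{Ktheory}
Let $G_c$ and $G^\vee_c$ be maximal compact subgroups. In the situation of Theorem \ref{mirror} there is a rational isomorphism
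\[
K_*(C_0(R_G)\rtimes G_c)\cong K_*(C_0(R_{G^\vee})\rtimes G_c^\vee).
\]
\end{corollary}

Theorem \ref{mirror} comes from two finer statements. They concern a root datum together with a finite group $\cW$ of automorphisms containing its Weyl group. We denote such an \emph{extended root datum} by $\cD$. As $t_0$ varies, the cohomology of the corresponding moduli space forms a local system on an open subset of $T$. Its composition factors are Kummer sheaves $\cL_\theta$, that is, fibres of the Poincar\'e bundle at torsion points $\theta\in T^\vee$. Let $h(\cD,\theta)$ be the array of multiplicities of $\cL_\theta$, indexed by degree and weight and normalised as in Section \ref{multiplicities}. The \emph{endoscopic datum} $\cD_\theta$ has as roots those $\alpha$ with $\alpha^\vee(\theta)=1$, and as group the stabiliser of $\theta$ in $\cW$.

\begin{theorem}\label{endoscopy}
For every extended root datum $\cD$ and every torsion point $\theta\in T^\vee$ we have $h(\cD,\theta)=h(\cD_\theta,1)$.
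\end{theorem}

\begin{theorem}\label{stable}
For every extended root datum $\cD$ we have $h(\cD,1)=h(\cD^\vee,1)$.
\end{theorem}

\section{Background}

\subsection{Extended root data}

\begin{definition}
An \emph{extended root datum} $\cD$ is a reduced root datum $(X^*,\Phi,X_*,\Phi^\vee)$, with a positive system $\Phi^+$ and a finite group $\cW\subset\mathrm{GL}(X^*)$ of automorphisms which contains the Weyl group $W(\Phi)$. A \emph{subdatum} $\cD'$ has the same lattices, roots $\Phi'\subset\Phi$ with the same coroots, positive system $\Phi'\cap\Phi^+$, and group $\cW'\subset\cW$. The dual $\cD^\vee$ is the dual root datum with the same group $\cW$.
\end{definition}

We have $\cW=W(\Phi)\rtimes\Omega$, where $\Omega$ is the stabiliser of $\Phi^+$. Put $N=|\Phi^+|$, let $T$ be the split torus with character lattice $X^*$, and let $T^\reg$ be the open subset where no root takes the value $1$. We identify the torsion subgroup of $T^\vee$ with $X^*\otimes\Q/\Z$.

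Let $H_\cD=H^\circ\rtimes\Omega$, where $H^\circ$ is the pinned split reductive group over $\Z$ with this root datum. More generally, a smooth affine group $H$ over an algebraically closed field has \emph{type $\cD$} if $H^\circ$ is reductive with this root datum and $N_H(T)/T=\cW$. In either case $B=TU$ denotes the Borel subgroup of $H^\circ$, and $u_\alpha$ parametrises the root subgroup of $\alpha$. Flags are points of $H/B$, and relative positions lie in $\cW$.

\subsection{Representation schemes}\label{schemes}

The definition of $\cC(\beta)$ makes sense for $H$. If $\alpha_l$ is the simple root of $\sigma_l$, then $\cC(\beta)$ is smoothly parametrised by
\begin{equation}\label{param}
c=h\,u_{\alpha_1}(z_1)\dot\sigma_1\cdots u_{\alpha_m}(z_m)\dot\sigma_m\,\tau u\,h^{-1},\qquad
y_l=h\,u_{\alpha_1}(z_1)\dot\sigma_1\cdots u_{\alpha_l}(z_l)\dot\sigma_lB,
\end{equation}
with $h\in H$, $\tau\in T$, $u\in U$. The formal monodromy is $\dot\sigma_1\cdots\dot\sigma_m\tau$, and $\cC(\beta,t)$ is smooth of dimension $2N+|\beta|$.

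We fix $t_1,\dots,t_k$ and let the formal monodromy at the puncture $0$ vary. Let $Z_H$ be the scheme of solutions of \eqref{relation} in $H^{2g}\times\cC(\beta_0)\times\prod_{i\geq1}\cC(\beta_i,t_i)$ for which the first flag at the puncture $0$ is $B$. Let $\mu:Z_H\to T$ be the formal monodromy at that puncture. Define $V_H\subset\mu^{-1}(T^\reg)$ by the condition $c_0\in T$ if $\beta_0$ is empty, and otherwise by the condition that the flag $y_N$ at the puncture $0$ is the standard flag opposite to $B$. By \eqref{star}, conjugation gives
\begin{equation}\label{slice}
U\times V_H\cong\mu^{-1}(T^\reg)\subset Z_H .
\end{equation}
The torus $T$ acts on $V_H$ and preserves $\mu$. For $t_0$ regular, $R_G=G\times^T\mu^{-1}(t_0)$ with the fibre taken in $V_G$.

Put $n=2g+k$. We regard $\ft^*$ as the zero weight space of $\fh^*$, and write $\fu_y$ for the Lie algebra of the unipotent radical of a flag $y$. The next lemma is a version of a calculation of Goldman \cite{Go}.

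\begin{lemma}\label{differential}
The scheme $V_H$ is smooth of dimension $2g\dim T+2(n-1)N+\sum_i|\beta_i|$ over the base. For $\xi\in\ft^*$, the zero scheme of the $1$-form $\la\xi,\mu^{-1}d\mu\ra$ is defined by the following conditions: all $a_j,b_j,c_i$ fix $\xi$, and $\xi$ vanishes on $\fu_y$ for every flag $y$ at every puncture.
\end{lemma}

\begin{proof}
Let $\phi$ be the left side of \eqref{relation}, as a map on $H^{2g}\times\cC(\beta_0)\times\prod_{i\ge1}\cC(\beta_i,t_i)$. Take a point of $V_H$ with values in any ring, and any $\xi\in\fh^*$. We ask when $\la\xi,d\phi\,\phi^{-1}\ra$ vanishes on all tangent vectors that preserve $\mu$, working through the factors from the left.

Varying $a$ and $b$ in $[a,b]$ gives the images of $1-\Ad(aba^{-1})$ and $\Ad(a)-\Ad([a,b])$. These are annihilated by $\xi$ exactly when $aba^{-1}$ and $ab$ fix $\xi$, that is, when $a$ and $b$ do. For $c_i$ we use \eqref{param}. Varying $h$ gives the condition that $c_i$ fixes $\xi$. Varying $u$ gives $\xi(\fu_{y_m})=0$. Varying $z_l$ gives a line which, with $\fu_{y_{l-1}}\cap\fu_{y_l}$, spans $\fu_{y_{l-1}}$. So we obtain exactly the conditions in the statement.

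These conditions force $\xi\in\ft^*$, since either $\xi$ is fixed by $c_0\in T^\reg$ or it vanishes on all positive and all negative root spaces. Varying $\tau$ in the factor $c_0$ then shows that $\la\xi,d\phi\,\phi^{-1}\ra=\la\xi,\mu^{-1}d\mu\ra$. In particular the left side vanishes identically only if $\xi=0$, so $\phi$ is smooth along $V_H$. Moreover, for $\xi\in\ft^*$ the form $\la\xi,\mu^{-1}d\mu\ra$ vanishes on $\ker d\phi$ exactly when it factors through $d\phi$, hence exactly when the conditions hold. Since the part of $\phi^{-1}(1)$ over $T^\reg$ is $H\times^TV_H$, the lemma follows.
\end{proof}

Now work over an algebraically closed field. Let $H'\subset H$ be a closed subgroup containing $T$ whose type is a subdatum $\cD'$, and use primes for the objects attached to it. Let $\cB'$ be the union of the closed orbits $H'rB/B$ for $r\in\cW$.

\begin{lemma}\label{clean}
The following hold as statements about schemes.
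\begin{enumerate}
\item[(a)] $\cB'\cap UvB/B=U'vB/B$ for $v\in\cW$.
\item[(b)] The pairs in $\cB'\times\cB'$ of relative position $w$ form the disjoint union of the $H'$-orbits of $(rB,rwB)$, for $r\in\cW'\backslash\cW$.
\item[(c)] The stabiliser of $(rB,rwB)$ in $H'$ is generated by $T$ and the root subgroups for $\Phi'\cap r\Phi^+\cap rw\Phi^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
On points this is the Bruhat decomposition of $H'$. By homogeneity it remains to compare tangent spaces at $T$-fixed points. In each case the tangent space of the scheme-theoretic intersection is the part of the corresponding tangent space for $H$ with weights in $\Phi'\cup\{0\}$. This is also the tangent space of the reduced scheme.
\end{proof}

A loop word is the same as a closed gallery of Weyl chambers based at the dominant chamber. Choose representatives $r$ for $\cW'\backslash\cW$ with $r\Phi^+\supset\Phi'^+$. Translating the gallery of $\beta$ by $r$ and recording the $\Phi'$-chambers that it visits gives a loop word $\beta^r$ for $\cD'$. The subscheme of $\cC(\beta,t)$ on which $c\in H'$ and all $y_l\in\cB'$ is then
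\begin{equation}\label{restriction}
\coprod_r\cC'(\beta^r,r(t)).
\end{equation}
Indeed, suppose $y_0\in H'rB/B$, and write $r\sigma_1\cdots\sigma_l=\rho_ld_l$ with $\rho_l\in W(\Phi')$ and $d_l\Phi^+\supset\Phi'^+$. By Lemma \ref{clean}(b), $y_l=h_ld_lB$ for a unique flag $y_l'=h_lB'$ of $H'$. A step across a wall outside $\Phi'$ leaves $y_l'$ unchanged, and a step across a wall of $\Phi'$ is the corresponding step for $H'$. With matching decorations $\pos(\tilde y_{l-1},\tilde y_l)=\dot d_{l-1}^{-1}\pos'(\tilde y'_{l-1},\tilde y'_l)\dot d_l$, so the formal monodromies differ by the action of $r$.

We therefore allow a finite list of pairs $(\beta_i,t_i)$ at each puncture $i\geq1$, and take the disjoint union of the resulting schemes. A subdatum always carries the lists given by \eqref{restriction}. At the puncture $0$ it carries the single word $\beta_0^1$, which again satisfies \eqref{star}. This restriction is transitive, and on words it depends only on the groups and their arrangements of walls. We suppress the lists from the notation. With these conventions $V_{H'}$, restricted to $T^\reg$, is the closed subscheme of $V_H$ on which all $a_j,b_j,c_i$ lie in $H'$ and all flags lie in $\cB'$. The same holds for $Z_{H'}$.

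\begin{lemma}\label{untwist}
If $H$ has type $\cD$, there is a $T$-equivariant isomorphism $V_H\cong V_{H_\cD}$ which multiplies $\mu$ by a locally constant function. It respects the subschemes attached to subgroups $H'$.
\end{lemma}

\begin{proof}
Lift each $\omega\in\Omega$ to $\nu_\omega\in H$ preserving a pinning, with $\nu_1=1$. Send $h\nu_\omega$ to $(h,\omega)$ for $h\in H^\circ$. This is an isomorphism of schemes which commutes with left and right multiplication by $H^\circ$ and preserves the normaliser of $T$. The lifts multiply correctly modulo the centre of $H^\circ$. So the map changes the left side of \eqref{relation} by a central element of $H^\circ$ which depends only on the components containing the $a_j,b_j$. We absorb this element in $c_0$.
\end{proof}

\subsection{Kummer sheaves and nearby cycles}

We use $\Ql$-sheaves, and fix an identification of the roots of unity in $\overline\Q$ with those in $\Ql$. The direct image of $\Ql$ under the $m$-th power map of $\Gm$ is a sum of rank one \emph{Kummer sheaves}. Let $\cK_m$ be the summand given by the chosen identification. For $\theta=\lambda/m\in X^*\otimes\Q/\Z$ put $\cL_\theta=\lambda^*\cK_m$. In characteristic $p$ we only allow $\theta$ of order prime to $p$.

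Let $K$ be a finite extension of $\Q_p$, where $p\neq\ell$, with ring of integers $\fo$ and residue field $\kappa$. We shall enlarge $K$ finitely many times without comment. For an $\fo$-scheme, let $\Psi$ be the nearby cycles functor. It takes complexes on the generic fibre to complexes on the geometric special fibre with an action of the Galois group of $K$. We use the following facts.
\begin{itemize}
\item $\Psi$ commutes with smooth inverse images and proper direct images. On a smooth $\fo$-scheme it sends a lisse sheaf defined over $\fo$ to its restriction to the special fibre. There are natural maps $\mu_!\Psi\to\Psi\mu_!$ and $\iota^*\Psi\to\Psi\iota^*$ for separated morphisms $\mu,\iota$ of finite type \cite[XIII]{SGA7}.
\item $\Psi$ commutes with external tensor products \cite[Th\'eor\`eme 4.7]{I}.
\item Let $\Gm$ act on an affine $\fo$-scheme of finite type. On equivariant complexes, $\Psi$ commutes with hyperbolic localisation, that is, with restriction to the attractor followed by compactly supported direct image to the fixed locus \cite[Corollary to Theorem B]{R}.
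\end{itemize}

\begin{lemma}\label{kummer}
Let $\cK$ be a non-trivial Kummer sheaf of $p$-power order on $\mathbb{G}_{m,K}$.
\begin{enumerate}
\item[(a)] If $f$ is a unit on a smooth $\fo$-scheme, then $\Psi(f^*\cK)$ vanishes at each point of the special fibre where $df\neq0$.
\item[(b)] Let $q=\sum_{a=1}^mx_ay_a$. On the open subset $1+q\neq0$ of $\A^{2m}$, the complex $\Psi((1+q)^*\cK)$ is supported at the origin, where it has rank one and lies in degree $2m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), smooth base change reduces us to the identity map of $\Gm$. The $p^e$-th power map is finite and is a universal homeomorphism on the special fibre. So the nearby cycles of its direct image have rank one, and this is accounted for by the trivial summand.

In (b) the support is given by (a). Let $\Gm$ act with weight $1$ on the $x_a$ and weight $-1$ on the $y_a$. The attractor is a copy of $\A^m$ on which $q=0$, so the stalk at the origin is $R\Gamma_c(\A^m,\Ql)$.
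\end{proof}

\section{A cell decomposition of $V_H$}

Call a smooth morphism $\pi$ of relative dimension $\delta$ an \emph{acyclic fibration} if the trace map $\pi_!\Ql\to\Ql(-\delta)[-2\delta]$ is an isomorphism. Iterated affine space bundles are examples. In this section $H$ is either $H_\cD$ or a group of type $\cD$, and we may assume that each list has a single entry.

\subsection{Construction of the cells}

To a point of $Z_H$ we attach a polygon of flags. Begin with the flags $B=y_0,\dots,y_m=c_0B$ at the puncture $0$. Then take the remaining factors of \eqref{relation} from right to left. Let $x$ be the last flag reached.
\begin{itemize}
\item For a factor $c_i$ with flags $y_0,\dots,y_m$, append $y_0,\dots,y_m,c_ix$.
\item For a factor $[a,b]$, append $ba^{-1}b^{-1}x,\ a^{-1}b^{-1}x,\ b^{-1}x,\ [a,b]x$.
\end{itemize}
By \eqref{relation} we return to $B$. The sides $(y_{l-1},y_l)$ are called \emph{free}. The other sides form $n$ pairs, and the two sides of a pair are matched, with reversal of direction, by one of $a_j,b_j^{-1},c_i$. The sides matched by the $a_j$ and $b_j^{-1}$ are the \emph{handle sides}. The vertices $B$, $c_0B$, $c_ix$ and the ends of the handle sides are the \emph{main vertices}.

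Conversely, take a closed polygon based at $B$ whose free sides have the prescribed relative positions, together with $n$ matching elements. It comes from a unique point of $Z_H$ provided that the formal monodromies at the punctures $i\geq1$ are the $t_i$.

Fix the relative positions of the paired sides. Write each as a reduced word followed by an element of $\Omega$, and subdivide the side accordingly. The polygon becomes a closed gallery $x_0=B,x_1,x_2,\dots$, whose $l$-th step has relative position $\sigma_l$. Here $\sigma_l$ is either in $\Omega$ or the reflection in a simple root $\alpha_l$. Put
\[
r_l=\sigma_1\cdots\sigma_l,\qquad\gamma_l=r_{l-1}\alpha_l .
\]
At a main vertex, $r_l$ is a product of positions of handle sides.

Next fix the elements $v_l\in\cW$ with $x_l\in Uv_lB/B$. This defines a locally closed $B$-stable subscheme $\tilde C\subset Z_H$, and we call $C=\tilde C\cap V_H$ a \emph{cell}. A step of type $\Omega$ involves no choice. For the other steps write $x_{l-1}=u\dot vB$, $\alpha=\alpha_l$ and $\sigma=\sigma_l$. There are three possibilities.
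\begin{itemize}
\item A \emph{rise}: $v\alpha>0$, $v_l=v\sigma$, and $x_l=u\dot v\,u_\alpha(z)\dot\sigma B$ with $z\in\A^1$.
\item A \emph{fall}: $v\alpha<0$, $v_l=v\sigma$, and $x_l=u\dot v\dot\sigma B$.
\item A \emph{stay}: $v\alpha<0$, $v_l=v$, and $x_l=u\dot v\,u_{-\alpha}(z_l)B$ with $z_l\in\Gm$.
\end{itemize}
We only consider sequences $(v_l)$ of this form that end at $1$. The closure of a Bruhat stratum is a union of strata of smaller length. So the cells can be ordered in such a way that every initial union is open.

Let $\Lambda_C\subset X_*$ be generated by the subgroups $(1-w)X_*$, for $w$ the position of a handle side, and the coroots $\gamma_l^\vee$ of the stays. We say that $C$ is \emph{adapted} to a subdatum $\cD'$ if all these $w$ lie in $\cW'$ and all these $\gamma_l$ lie in $\Phi'$.

\begin{proposition}\label{cells}
For each cell $C$ there is a split torus $S$, on which $T$ acts by translations, and a factorisation
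\[
\mu:C\longrightarrow\mu_S^{-1}(T^\reg)\xrightarrow{\ \mu_S\ }T .
\]
The first map is an equivariant acyclic fibration. The map $\mu_S:S\to T$ is a translate of a homomorphism which sends the cocharacter lattice onto $\Lambda_C$. It depends on $t_1,\dots,t_k$ only through a factor $\prod_iw_i(t_i)^{-1}$ with $w_i\in\cW$.
\end{proposition}

\begin{proof}
The galleries with given $(v_l)$ are parametrised by one copy of $\A^1$ for each rise and one copy of $\Gm$ for each stay. Decorate $x_l=u\dot v_lB$ by $\tilde x_l=u\dot v_lU$, which is a $U$-equivariant choice. The three formulae above show that $\pos(\tilde x_{l-1},\tilde x_l)$ is constant for a rise or a fall. For a stay it is $\alpha_l^\vee(z_l)^{-1}$ times a constant. Along a reduced gallery $\pos$ is multiplicative.

Let $h$ match a side $(x,y)$ of position $w$ with the side $(x',y')$, where $x$ is a main vertex. Write $h\tilde x=\tilde x'\tau$ and $h\tilde y=\tilde y'\tau'$ with $\tau,\tau'\in T$. Then
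\begin{equation}\label{match}
\pos(\tilde x,\tilde y)=\tau^{-1}\pos(\tilde x',\tilde y')\,\tau' .
\end{equation}
Given the gallery, the possible $h$ form a torsor under $B\cap wBw^{-1}$. So $\tau$ is arbitrary, and for fixed $\tau$ they form an affine space. For a handle there is no further condition. For $h=c_i$, the requirement that the formal monodromy be $t_i$ determines $\tau'$, and hence $\tau$.

Let $S=T^{2g}\times\Gm^{\#\mathrm{stays}}$, with coordinates the $\tau$ of the handle pairs and the $z_l$. Then $\tilde C\to S$ is a $U$-invariant iterated affine space bundle, and $T$ acts on the coordinates by translations. By \eqref{slice}, $C\to\mu_S^{-1}(T^\reg)$ will be an acyclic fibration once we know that $\mu$ factors through $S$.

To compute $\mu$, follow a decorated main vertex around the polygon. A factor $[a,b]$ multiplies the decoration by $\tau\tau'^{-1}$ for each of its two pairs, and a factor $c_i$ multiplies it by $\tau$. Hence $\mu$ is the product of $\pos$ along the free sides of the puncture $0$, divided by all of these contributions. By \eqref{match}, up to a constant it is a product of
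\begin{itemize}
\item a factor $w^{-1}(\tau)\tau^{-1}$ for each handle pair,
\item a factor $w(t_i)^{-1}$ for each $i\geq1$, and
\item a factor $(r^{-1}\gamma_l^\vee)(z_l)^{\pm1}$ for each stay, where $r$ is the value of $r_{l'}$ at a main vertex $x_{l'}$.
\end{itemize}
Such an $r$ is a product of positions of handle sides, so it acts trivially modulo the image of the first kind of factor. The image lattice is therefore $\Lambda_C$.
\end{proof}

\subsection{Cells and subgroups}

\begin{proposition}\label{subcells}
Work over an algebraically closed field, and let $H'\subset H$ be as in Section \ref{schemes}. The scheme $C\cap V_{H'}$ is empty unless $C$ is adapted to $\cD'$. If $C$ is adapted, then $C\cap V_{H'}$ is an acyclic fibration over $\mu_S^{-1}(T^\reg)$. Its codimension in $C$ is half the codimension of $V_{H'}$ in $V_H$ at its points.
\end{proposition}

\begin{proof}
On $\tilde C\cap Z_{H'}$ all vertices of the polygon lie in $\cB'$. By Lemma \ref{clean}(b) each side is an $H'$-translate of a pair of $T$-fixed flags, so the subdividing flags also lie in $\cB'$. Thus $\tilde C\cap Z_{H'}$ is the subscheme on which all $x_l$ lie in $\cB'$ and all matching elements lie in $H'$. By Lemma \ref{clean}(b) and induction, $x_l\in H'r_lB/B$ and so $v_l\in\cW'r_l$. The main vertices lie in $H'B/B$, so the positions of the handle sides lie in $\cW'$.

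Consider one step. By Lemma \ref{clean}(a) we can write $x_{l-1}=u\dot v_{l-1}B$ with $u\in U'$. If $\gamma_l\in\Phi'$, then every flag in position $\sigma_l$ from $x_{l-1}$ lies in $\cB'$. If $\gamma_l\notin\Phi'$, then by Lemma \ref{clean}(b,c) those that lie in $\cB'$ form the single reduced point $u\dot v_{l-1}\dot\sigma_lB$, and this is not a stay. So $C$ must be adapted.

Suppose that it is adapted. The galleries in $\cB'$ are then obtained by freezing the parameters of the rises with $\gamma_l\notin\Phi'$. The two sides of a pair lie in the $H'$-orbit of $(B,wB)$. By Lemma \ref{clean}(c), the matching elements in $H'$ with a given $\tau$ form an affine space of dimension $N'-e_w$, where $e_w=|\Phi'^+\cap w\Phi^-|$. Hence $\tilde C\cap Z_{H'}\to S$ is an iterated affine space bundle. Applying \eqref{slice} to $H'$ gives the acyclic fibration.

It remains to count dimensions. Each side of the pair has $e_w$ steps with $\gamma_l\in\Phi'$. Let $b'$ be the number of free steps with $\gamma_l\in\Phi'$, which is the total length of the restricted words. The number $|\Phi'^+\cap v_l\Phi^-|$ goes up by one at a rise with $\gamma_l\in\Phi'$, goes down by one at such a fall, and is otherwise unchanged. It begins and ends at $0$. So the number of these rises is $\sum_{\text{pairs}}e_w+\frac12(b'-\#\mathrm{stays})$, and the fibres of $C\cap V_{H'}\to S$ have dimension
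\[
(n-1)N'+\tfrac12(b'-\#\mathrm{stays}).
\]
By Lemma \ref{differential}, $V_{H'}$ has dimension $2g\dim T+2(n-1)N'+b'$ at these points. Comparing with the case $H'=H$ gives the codimension.
\end{proof}

\subsection{The multiplicities $h(\cD,\theta)$}\label{multiplicities}

Let $V=V_{H_\cD}$, over a number field, a $p$-adic field or a finite field. The locally constant function $d=\dim V-2\dim T$ is even. Put
\[
\cF=\mu_!\,\Ql[d](d/2),\qquad\text{for }\mu:[V/T]\to T^\reg .
\]
We compute with the quotient stack by the Borel construction. Let $E=(\A^M\setminus0)^{\dim T}$, and for a $T$-scheme $Y$ write $Y^E=(Y\times E)/T$. In any given degree, and for $M$ large, $\cF$ is obtained by replacing $[V/T]$ with $V^E$ and applying $[2\dim E](\dim E)$.

Let $T^\circ\subset T^\reg$ be the complement of the images of those $\mu_S$ that are not surjective. This is open and dense in every characteristic. For a cell with $\mu_S$ surjective, let $T_S$ be the quotient of $S$ by the identity component of the kernel. Over $T^\reg$ the map $\mu$ factors as
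\begin{equation}\label{chain}
C^E\longrightarrow S^E\longrightarrow T_S\times(E/T)\longrightarrow T_S\longrightarrow T .
\end{equation}
These maps are, in order, an acyclic fibration, a Zariski locally trivial torus bundle, a projection whose fibre is a product of projective spaces, and a translate of an isogeny.

So after a finite extension of the base field, the contribution of each cell to $\cF$ has lisse cohomology sheaves, with composition factors of the form $\cL_\theta(-j)$. By the spectral sequence of the filtration by cells, the same is true of $\cH^a\cF$ on $T^\circ$. The sheaves $\cL_\theta(-j)$ remain pairwise non-isomorphic on dense open subsets and over finite extensions.

\begin{definition}
In characteristic $0$, let $h^{a,j}(\cD,\theta)$ be the multiplicity of $\cL_\theta(-j)$ in $\cH^a\cF|_{T^\circ}$, and let $h(\cD,\theta)$ be the array of these numbers. In characteristic $p$ we write $h_p(\cD,\theta)$.
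\end{definition}

Translation of $\mu$ does not affect the multiplicities. By Lemma \ref{untwist} they can therefore be computed with any group of type $\cD$.

\begin{lemma}\label{hodge}
The numbers $h^{a,j}(\cD,\theta)$ do not depend on $t_1,\dots,t_k$ or on $\ell$. For complex points $t_1,\dots,t_k$ and $t_0\in T^\circ$, the stalk $(\cH^a\cF)_{t_0}$ is of Hodge--Tate type, and its graded piece of weight $2j$ has dimension $\sum_\theta h^{a,j}(\cD,\theta)$. The same holds for $V_{H'}$ and $\cD'$, with the open set $T^\circ$ defined by the cells of $V_H$.
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_k$ vary as well. By Proposition \ref{cells}, $S\times T^k\to T\times T^k$ is again a translate of a homomorphism. The argument above gives lisse sheaves on an open subset of $T^{k+1}$ whose slices are the sets $T^\circ$, and their composition factors are Tate twists of Kummer sheaves on $T^{k+1}$. So the multiplicities are the same on every slice.

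The spectral sequence of the cells also exists in singular cohomology, where it respects mixed Hodge structures. By \eqref{chain} its first page is of Hodge--Tate type, and on that page the weight filtration agrees with the filtration by Tate twists. Passing to the associated graded is exact for both filtrations. So $h^{a,j}(\cD,\theta)$ is the multiplicity of $\cL_\theta$ in the part of weight $2j$ of the limit, which does not involve $\ell$. For $V_{H'}$ we use the cells $C\cap V_{H'}$ and Proposition \ref{subcells}.
\end{proof}

Until Section \ref{proofmirror} we take $t_1=\dots=t_k=1$. This choice is preserved by the restriction \eqref{restriction}.

\section{Bad reduction and endoscopic groups}

\subsection{Critical loci in characteristic $p$}

Coadjoint stabilisers in characteristic $p$ were studied by Kac and Weisfeiler \cite{KW}. We need the following form of their description.

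\begin{lemma}\label{stabiliser}
Let $H$ have type $\cD$ and let $\xi\in\ft^*$. The stabiliser scheme $H'$ of $\xi$ is a group of type $\cD'$, where $\Phi'=\{\alpha:\xi(d\alpha^\vee)=0\}$ and $\cW'$ is the stabiliser of $\xi$ in $\cW$. The zero scheme of $\la\xi,\mu^{-1}d\mu\ra$ on $V_H$ is $V_{H'}$.
\end{lemma}

\begin{proof}
The Lie algebra of $H'$ is $T$-stable, so it is spanned by $\ft$ and the root vectors $e_\alpha$ with $\xi([e_\alpha,e_{-\alpha}])=0$. These are the $e_\alpha$ with $\alpha\in\Phi'$. The only root vector whose image under $\Ad u_\alpha(z)$ has a component in $\ft$ is $e_{-\alpha}$, and that component is a multiple of $d\alpha^\vee$. So $H'$ contains the root subgroups for $\Phi'$, and it is smooth by comparison of dimensions. Its identity component is reductive because $\Phi'=-\Phi'$. The description of $\cW'$ is immediate.

By Lemma \ref{differential} it remains to show that the closed subscheme $\{y:\xi(\fu_y)=0\}$ of $H/B$ equals $\cB'$. It contains $\cB'$. At a $T$-fixed flag $rB$ its tangent space consists of the $v$ with $\xi([v,\fu_{rB}])=0$, and this is the tangent space of $\cB'$. Hence the two schemes agree near every $T$-fixed flag. The locus where they differ is closed and $T$-stable in a projective variety, and it has no fixed point. So it is empty.
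\end{proof}

\begin{proposition}\label{tower}
Let $H=H_\cD$ over $\Fp$, let $\lambda\in X^*$, and put $f=\lambda\circ\mu$. There are subgroups $H=H_0\supset H_1\supset\cdots$ containing $T$, with $H_i$ of type $\cD_{\lambda/p^i}$, such that the schemes $Y_i=V_{H_i}\subset V_H$ have the following properties. There is a unit $f_i$ on $Y_i$ with $f|_{Y_i}=f_i^{p^i}$, and $Y_{i+1}$ is the critical scheme of $f_i$.
\end{proposition}

\begin{proof}
The datum $\cD_{\lambda/p^i}$ has roots $\Phi_i=\{\alpha:\la\lambda,\alpha^\vee\ra\in p^i\Z\}$ and group $\cW_i=\{w:w\lambda-\lambda\in p^iX^*\}$. Suppose that $H_i$ has been constructed. By Lemma \ref{untwist} we may replace it with the semidirect product of the same type. This changes $f$ only by a locally constant factor.

Enlarge the character lattice to $\hat X^*=X^*\oplus\Z\hat\lambda$, with
\[
w\hat\lambda=\hat\lambda+\frac{w\lambda-\lambda}{p^i},\qquad
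\la\hat\lambda,\alpha^\vee\ra=\frac{\la\lambda,\alpha^\vee\ra}{p^i}
\qquad(w\in\cW_i,\ \alpha\in\Phi_i).
\]
This is an extended root datum, and its group $\hat H$ is a central extension of $H_i$ by $\Gm$. Each $c_j$ with $j\geq1$ has a unique lift with formal monodromy $1$. So $V_{\hat H}\to V_{H_i}$ is a $\Gm^{2g}$-torsor, and the formal monodromy $\hat\mu$ is constant on its fibres. Thus $\hat\lambda\circ\hat\mu$ descends to a unit $f_i$.

The weight $p^i\hat\lambda-\lambda$ is $\cW_i$-invariant, so it extends to a character of $\hat H$. By \eqref{param} this character takes the same value on each $c_j$ as on its formal monodromy. By \eqref{relation} it is therefore trivial on $\hat\mu$. Hence $f=f_i^{p^i}$.

Critical schemes are compatible with smooth pullback. Apply Lemma \ref{stabiliser} to $\hat H$ and $\xi=d\hat\lambda$. The stabiliser has roots $\{\alpha:p\mid\la\hat\lambda,\alpha^\vee\ra\}=\Phi_{i+1}$ and group $\{w:w\hat\lambda-\hat\lambda\in p\hat X^*\}=\cW_{i+1}$. It contains the central $\Gm$, and we take $H_{i+1}$ to be its image in $H_i$.
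\end{proof}

\subsection{A stationary phase formula}

In general the subgroups $H_i$ do not lift to characteristic $0$, and neither do the subschemes $Y_i$. The cells do lift, and this turns out to be enough. The next proposition makes no reference to groups.

\begin{proposition}\label{phase}
Let $V$ be a smooth $\fo$-scheme of finite type, partitioned into finitely many locally closed subschemes $C$ which are smooth over $\fo$. Let $f$ be a unit on $V$. Let $V_\kappa=Y_0\supset\dots\supset Y_e=Y$ be smooth closed subschemes, with units $f_i$ on $Y_i$, such that $f|_{Y_i}=f_i^{p^i}$ and $Y_{i+1}$ is the critical scheme of $f_i$ for $i<e$. Suppose that whenever $C$ meets $Y_i$,
\begin{enumerate}
\item[(i)] $f|_C$ is a $p^i$-th power, and
\item[(ii)] $C\cap Y_i$ is smooth, and its codimension in $C_\kappa$ is half that of $Y_i$ in $V_\kappa$.
\end{enumerate}
Let $\cG=f^*\cK_{p^e}$, and let $2m$ be the locally constant codimension of $Y$. Then
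\[
\Psi\cG\cong\overline{\Q}_{\ell,Y}(-m)[-2m].
\]
If $C$ meets $Y$, then the map $(\Psi\cG)|_C\to\Psi(\cG|_C)=\Ql$ is the Gysin map of $C\cap Y\subset C_\kappa$ composed with an automorphism.
\end{proposition}

\begin{proof}
For the local arguments we work over the strict henselisation of $\fo$. By (ii) the codimension of $Y_{j+1}$ in $Y_j$ is even, say $2m_j$. A \emph{chart of depth $i$} at a point of $Y_i$ is an \'etale neighbourhood with an \'etale map to $A\times\prod_{j<i}\A^{2m_j}$, where $A$ is smooth, subject to two conditions. For $j\leq i$, the subscheme $Y_j$ is cut out in the special fibre by the coordinates of the first $j$ affine factors. Also
\begin{equation}\label{normal}
f=F\cdot\prod_{j<i}(1+q_j)^{p^j},
\end{equation}
where $F$ is a unit on $A$ and $q_j$ is the form $\sum_ax_ay_a$ on $\A^{2m_j}$.

\medskip
\emph{Step 1. Let $z$ be a point of $Y_i$ in a chart of depth $i$, and let $C$ be the piece containing $z$. After interchanging some of the $x_a$ with the corresponding $y_a$, the subscheme $D$ on which all the $y$-coordinates vanish is transverse to $C$ at $z$.}

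For $j<i$, identify $T_zY_j/T_zY_{j+1}$ with the $j$-th affine factor. Let $\Pi_j$ be the image in it of $T_z(C\cap Y_j)$. By (ii), $\dim\Pi_j=m_j$. On the special fibre $F$ is a $p^i$-th power. So by \eqref{normal} the Hessian of $f_j$ at $z$ is a non-zero multiple of the polar form of $q_j$. By (i) the restriction of $f_j$ to $C\cap Y_j$ is a $p$-th power, so $\Pi_j$ is isotropic for this form.

A maximal isotropic subspace $\Pi$ has a complement spanned by one vector from each hyperbolic pair $(\epsilon_a,\epsilon'_a)$. To see this, choose $I$ so that the $\epsilon_a$ with $a\in I$ span a complement to $\Pi\cap\la\epsilon_a\ra_a$ in $\la\epsilon_a\ra_a$, and add the $\epsilon'_a$ with $a\notin I$. A vector of $\Pi$ in this span is orthogonal to every $\epsilon_a$, so it lies in $\la\epsilon_a\ra_a$ and is zero.

We choose the $y$-coordinates accordingly in each factor. Descending induction on $j$ gives $T_zY_j\subset T_zC+T_zD$, which for $j=0$ is transversality. In particular $D\cap C$ is smooth over the base at $z$. By (ii) its special fibre has the same dimension as $C\cap Y_i$, so the two agree near $z$.

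\medskip
\emph{Step 2. In a chart of depth $i$, the unit $F$ is \'etale locally a $p^i$-th power.}

Shrink $A$ so that its special fibre is irreducible. Take a general point $z$ of $Y_i$ in the chart, so that the piece $C$ through $z$ contains a neighbourhood of $z$ in $Y_i$. By Step 1, $D\cap C\to A$ is \'etale at $z$. On $D$ we have $f=F$, and on $C$ the function $f$ is a $p^i$-th power.

Consider the \'etale cover of the generic fibre of $A$ obtained by extracting a $p^i$-th root of $F$. We have just shown that the normalisation of $A$ in this cover is \'etale over the generic point of the special fibre. By Zariski--Nagata purity it is \'etale everywhere. So the cover splits \'etale locally, and the resulting root of $F$ is a unit because $A$ is normal.

\medskip
\emph{Step 3. Every point of $Y_i$ has a chart of depth $i$.}

This is trivial for $i=0$. Suppose that $z\in Y_{i+1}$ has a chart of depth $i$. By Step 2 we can write $F=F_1^{p^i}$, and then $F_1$ reduces to $f_i$. Choose \'etale coordinates $(u,w)$ on $A$ such that $Y_{i+1}$ is given by $w=0$ in the special fibre.

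The tangent space of a critical scheme is the kernel of the Hessian, so the Hessian of $f_i$ in the variables $w$ is invertible. By Hensel's lemma we can solve $\partial F_1/\partial w=0$ for $w$ as a function of $u$, and translate $w$ so that the solution is $w=0$. Then
\[
F_1(u,w)=F_1(u,0)\Big(1+\sum a_{bc}(u,w)\,w_bw_c\Big).
\]
The sum is a quadratic form of even rank over the strictly henselian local ring at $z$, and its polar form is non-degenerate. Such a form is hyperbolic, including when $p=2$ \cite[XII, \S1]{SGA7}. A linear change of the $w_b$ over this ring turns it into $q_i$, and gives a chart of depth $i+1$.

\medskip
\emph{Step 4. The complex $\Psi\cG$ is $\cE[-2m]$, where $\cE$ is a lisse sheaf of rank one on $Y$.}

In a chart of depth $i$ with $F=F_1^{p^i}$, the sheaf $\cG$ is the external product of $F_1^*\cK_{p^{e-i}}$ and the sheaves $(1+q_j)^*\cK_{p^{e-j}}$ for $j<i$. At a point of $Y_i\setminus Y_{i+1}$ with $i<e$, the first factor has no nearby cycles by Lemma \ref{kummer}(a). At a point of $Y_e$ the first factor is constant, and Lemma \ref{kummer}(b) applies to the others. The claim follows from the K\"unneth formula for $\Psi$.

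\medskip
\emph{Step 5. Identification of $\cE$.}

Let $C$ meet $Y$. By (i) the sheaf $\cG|_C$ is constant, and we trivialise it. By adjunction and purity, the map $(\Psi\cG)|_C\to\Ql$ is the composite of a Galois equivariant map
\begin{equation}\label{Emap}
\cE|_{C\cap Y}\longrightarrow\Ql(-m)
\end{equation}
with the Gysin map. We show that \eqref{Emap} is non-zero at each point $z$.

Take a chart of depth $e$ at $z$, and take $D$ as in Step 1. It has codimension $m$, and $\cG|_D$ is constant by Step 2. On the generic fibre we have the Gysin map $\cG|_D(-m)[-2m]\to\cG$. By transversality it restricts on $C$ to the Gysin map of $D\cap C\subset C$. Now apply $\Psi$. The schemes $D$, $C$ and $D\cap C$ are smooth over the base, and the sheaves on them are constant. So the composite
\[
\Psi(\cG|_D)|_C(-m)[-2m]\longrightarrow(\Psi\cG)|_C\longrightarrow\Ql
\]
is the Gysin map of the special fibre of $D\cap C\subset C$, up to a non-zero scalar. Near $z$ this special fibre is $C\cap Y$. Hence \eqref{Emap} is non-zero at $z$, and so it is an isomorphism.

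Each component of $Y$ has a dense open subset that lies in a single piece $C$. As $Y$ is smooth, the isomorphism \eqref{Emap} extends from this subset to the whole component. Thus $\cE\cong\Ql(-m)$, and both assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{endoscopy}}

\begin{theorem}\label{specialise}
Let $\theta\in T^\vee$ have order a power of $p$, and let $\eta\in T^\vee$ have finite order prime to $p$. Then $h(\cD,\theta\eta)=h_p(\cD_\theta,\eta)$.
\end{theorem}

\begin{proof}
Write $\theta^{-1}=\lambda/p^e$, so that $\cD_\theta=\cD_{\lambda/p^e}$. Put $f=\lambda\circ\mu$ and $\cG=f^*\cK_{p^e}=\mu^*\cL_\theta^{-1}$. We work with $V=V_{H_\cD}$ over $\fo$ and restrict to $T^\circ$. We replace $V$, the cells, and the schemes $Y_i$ of Proposition \ref{tower} by their Borel constructions, without changing the notation.

On a cell $C$, the function $f$ is a constant times a character of $S$. We enlarge $K$ so that these constants are $p^e$-th powers. The character is divisible by $p^i$ exactly when $\lambda(\Lambda_C)\subset p^i\Z$, that is, when $C$ is adapted to $\cD_{\lambda/p^i}$. By Proposition \ref{subcells} the hypotheses of Proposition \ref{phase} are satisfied.

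We claim that the natural map
\begin{equation}\label{infinity}
\mu_!\Psi\cG\longrightarrow\Psi\mu_!\cG
\end{equation}
is an isomorphism. It is compatible with the filtration of $V$ by open unions of cells. On the graded piece for $C$ it is the composite
\[
\mu_!\big((\Psi\cG)|_C\big)\longrightarrow\mu_!\Psi(\cG|_C)\longrightarrow\Psi\mu_!(\cG|_C).
\]
The second arrow is an isomorphism by \eqref{chain}. Indeed, for the acyclic fibration this follows from smooth base change and the trace isomorphism. For the torus bundle it follows from the K\"unneth formula, since the sheaf is pulled back from the base. The last two maps in \eqref{chain} are proper.

Now consider the first arrow. If $C$ is not adapted to $\cD_\theta$, then $C$ does not meet $Y$, so the source is zero. The target is also zero by Lemma \ref{kummer}(a), because $\cG|_C$ is the smooth pullback of a non-trivial Kummer sheaf of $p$-power order on $S$. If $C$ is adapted, then by Proposition \ref{phase} the arrow is induced, up to an automorphism, by the Gysin map of $C\cap Y\subset C_\kappa$. Both schemes are acyclic fibrations over the same base, and the Gysin map commutes with their trace maps. So the arrow is an isomorphism, which proves the claim.

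Let $\cF_Y$ be the complex of Section \ref{multiplicities} formed from $Y=V_{H_e}$ in characteristic $p$. The integer $d$ for $Y$ is $2m$ less than that for $V$, so the shift and twist in Proposition \ref{phase} are absorbed by the normalisation. By \eqref{infinity} and the projection formula we obtain a Galois equivariant isomorphism
\[
\Psi(\cF\otimes\cL_\theta^{-1})\cong\cF_Y .
\]
Consider a composition factor $\cL_\zeta(-j)$ of $\cH^a\cF$. By Lemma \ref{kummer}(a), the nearby cycles of $\cL_{\zeta\theta^{-1}}(-j)$ vanish unless $\zeta\theta^{-1}$ has order prime to $p$. In that case they form the sheaf with the same name on the special fibre. All of these nearby cycles lie in degree $0$, so no cancellation can occur. Hence the multiplicity of $\cL_{\theta\eta}(-j)$ in $\cH^a\cF$ equals that of $\cL_\eta(-j)$ in $\cH^a\cF_Y$. Since $H_e$ has type $\cD_\theta$, the latter is $h_p^{a,j}(\cD_\theta,\eta)$.
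\end{proof}

Applying Theorem \ref{specialise} a second time, to $\cD_\theta$ and the pair $(1,\eta)$, gives
\[
h(\cD,\theta\eta)=h_p(\cD_\theta,\eta)=h(\cD_\theta,\eta).
\]
The orders of $\theta$ and $\eta$ are coprime, so $(\cD_\theta)_\eta=\cD_{\theta\eta}$. Theorem \ref{endoscopy} now follows by induction on the number of primes dividing the order of the torsion point. At each stage we may choose $\ell\neq p$, by Lemma \ref{hodge}.\qed

\section{Langlands Duality and $K$-theory}

\subsection{Proof of Theorem \ref{stable}}

Let $\cD$ and $\cD'$ be extended root data with the same group $\cW$, the same space $X^*\otimes\Q$ and the same dominant chamber. We say that they are \emph{$p$-isogenous} if $X'^*\subset X^*$ with index a power of $p$, and the roots of $\cD'$ are $q_\alpha\alpha$ for $\alpha\in\Phi$, where each $q_\alpha$ is a power of $p$. We use the same loop words for both.

\begin{lemma}\label{isogeny}
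If $\cD$ and $\cD'$ are $p$-isogenous then $h(\cD,1)=h(\cD',1)$.
\end{lemma}

\begin{proof}
By the isogeny theorem \cite[9.6.5]{Sp}, in characteristic $p$ there is a unique isogeny between the identity components of $H_\cD$ and $H_{\cD'}$ which induces the inclusion of lattices and sends $u_\alpha(z)$ to $u_{q_\alpha\alpha}(z^{q_\alpha})$ for simple $\alpha$. By uniqueness it commutes with $\Omega$, so it extends to $H_\cD\to H_{\cD'}$. It is finite, and bijective on geometric points. It also respects flags, relative positions and formal monodromy.

It therefore induces a universal homeomorphism $V_{H_\cD}\to V_{H_{\cD'}}$ lying over the universal homeomorphism $T\to T'$. In suitable bases the latter raises each coordinate to a power of $p$. The same powers give an equivariant universal homeomorphism $E\to E$, so the Borel constructions are also universally homeomorphic. Hence $\cF$ is the pullback of $\cF'$. Pullback along $T\to T'$ is a bijection on Kummer sheaves, so $h_p(\cD,1)=h_p(\cD',1)$. Now apply Theorem \ref{specialise} with $\theta=\eta=1$.
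\end{proof}

Choose a $\cW$-invariant inner product on $X^*\otimes\Q$ for which the shortest roots in each irreducible component have squared length $2$. It identifies $X_*\otimes\Q$ with $X^*\otimes\Q$, and $\alpha^\vee$ with $\alpha/c_\alpha$, where $c_\alpha\in\{1,2,3\}$. Let $\Phi^{(1)}=\Phi$. Let $\Phi^{(2)}$ be obtained from it by halving the roots with $c_\alpha=2$, and let $\Phi^{(3)}=\Phi^\vee$.

Call a $\cW$-stable lattice \emph{admissible} for $\Phi^{(i)}$ if it contains $\Phi^{(i)}$ and pairs integrally with the coroots of $\Phi^{(i)}$. The sum of two admissible lattices is admissible, and so is any $\cW$-stable lattice that lies between two admissible ones. By primary decomposition of the finite quotients, any two admissible lattices for $\Phi^{(i)}$ are linked by a chain of $p$-isogenies for various primes $p$.

Let $X_0$ be a $\cW$-stable lattice in the orthogonal complement of the roots. Then $\Z\Phi^{(i)}\oplus X_0$ is admissible for $\Phi^{(i)}$. Of the three resulting data, the first two are $2$-isogenous and the last two are $3$-isogenous. So $\cD$ and $\cD^\vee$ are linked by a chain of isogenies, and Lemma \ref{isogeny} gives $h(\cD,1)=h(\cD^\vee,1)$.\qed

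\subsection{Proof of Theorem \ref{mirror}}\label{proofmirror}

Let $(t_0,\dots,t_k)$ be generic. Let $V_0$ be the fibre of $\mu:V_G\to T$ over $t_0$, so that $\cM_G=[V_0/T]$.

Let $L\supset T$ be a proper Levi subgroup. Then $V_0$ does not meet $V_L$. For at a point of $V_L$, \eqref{param} and \eqref{restriction} show that $c_0\equiv t_0$ and $c_i\equiv w_i(t_i)$ modulo $[L,L]$ for some $w_i\in W$, and then \eqref{relation} contradicts genericity. This has three consequences.
\begin{itemize}
\item The stabiliser of a non-zero $\xi\in\ft^*$ is a proper Levi subgroup. So by Lemma \ref{stabiliser}, $\mu$ is smooth along $V_0$.
\item The fixed locus of $s\in T$ in $V_G$ is $V_{Z_G(s)}$. So no non-trivial subtorus fixes a point of $V_0$, and $\cM_G$ is a smooth Deligne--Mumford stack.
\item Suppose that $\mu_S$ is not surjective for a cell $C$. Then a non-zero $\xi\in X^*$ annihilates $\Lambda_C$, so $C$ is adapted to the stabiliser $L$ of $\xi$. By Proposition \ref{subcells}, $\mu(C)=\mu(C\cap V_L)$, which does not contain $t_0$. Hence $t_0\in T^\circ$.
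\end{itemize}

The inertia stack of $\cM_G$ is the union of the stacks $[V_0^s/T]$ over finitely many torsion points $s\in T$. We note that the shift $m$ in the definition of $H_\orb$ is the usual age. Indeed, at a fixed point the eigenvalues of $s$ on the tangent space to $\cC(\beta_i,t_i)$ are the $\alpha(s)$ for $\alpha\in\Phi$, together with the values at $s$ of the roots crossed by a closed gallery. These come in inverse pairs, as do the eigenvalues on $\mathfrak g$, and hence so do those on the tangent space to $\cM_G$.

The centraliser $Z_G(s)$ has type $\cD_s$, with roots $\{\alpha:\alpha(s)=1\}$ and group the stabiliser of $s$ in $W$. For torsion points $s\in T$ and $\theta\in T^\vee$ let $\cD_{s,\theta}=(\cD_s)_\theta$. Its roots and group are
\[
\{\alpha\in\Phi:\alpha(s)=1,\ \alpha^\vee(\theta)=1\}
\qquad\text{and}\qquad
\{w\in W:ws=s,\ w\theta=\theta\}.
\]
Put $d=\dim\cM_G$. By Lemma \ref{hodge} and Poincar\'e duality on each $[V_0^s/T]$, the orbifold cohomology is of Hodge--Tate type. Together with Theorem \ref{endoscopy} they give
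\begin{equation}\label{formula}
\dim\Gr_{2j}H^a_\orb(\cM_G)=\sum_{s,\theta}h^{d-a,\,d/2-j}(\cD_s,\theta)=\sum_{s,\theta}h^{d-a,\,d/2-j}(\cD_{s,\theta},1).
\end{equation}
The sums are over the torsion points of $T\times T^\vee$, and only finitely many terms are non-zero.

Now form the same sum for $G^\vee$. The dimension $d$ is unchanged, by Lemma \ref{differential}. The datum attached to the pair $(\theta,s)\in T^\vee\times T$ is the dual of $\cD_{s,\theta}$. It carries the same loop words, because restriction of words is transitive and depends only on the groups and their walls. By Theorem \ref{stable} the two sums agree term by term.\qed

\subsection{Proof of Corollary \ref{Ktheory}}

Choose $G_c$ so that $T_c=T\cap G_c$ is a maximal torus in it. By the Iwasawa decomposition,
\[
R_G=G\times^TV_0\cong G_c\times^{T_c}(\fu\times V_0).
\]
The Green--Julg theorem, induction and the Thom isomorphism identify $K_j(C_0(R_G)\rtimes G_c)$ with the compactly supported equivariant $K$-theory $K^j_{T_c}(V_0)$. The action of $T_c$ on $V_0$ is semialgebraic and has finite stabilisers. So the delocalised Chern character \cite[\S5]{AR} gives
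\[
K^j_{T_c}(V_0)\otimes\C\cong\bigoplus_{s\in T_c}\ \bigoplus_{a\equiv j\ (2)}H^a_c(V_0^s/T_c,\C).
\]
Each $V_0^s/T_c$ is an oriented orbifold whose dimension is congruent to $\dim T$ modulo $2$, and it has the same rational cohomology as $[V_0^s/T]$. By Poincar\'e duality, the rank of $K_j(C_0(R_G)\rtimes G_c)$ is therefore the sum of the orbifold Betti numbers of $\cM_G$ in degrees congruent to $j+\dim T$ modulo $2$. By Theorem \ref{mirror} this number is the same for $G$ and $G^\vee$.\qed

\begin{thebibliography}{KNWG}
\bibitem[AR]{AR} A. Adem and Y. Ruan, Twisted orbifold $K$-theory, Comm. Math. Phys. 237 (2003) 533--556.
\bibitem[Bo]{Bo} P. Boalch, Geometry and braiding of Stokes data; fission and wild character varieties, Ann. of Math. 179 (2014) 301--365.
\bibitem[BN]{BN} U. Bunke and T. Nikolaus, T-duality via gerby geometry and reductions, Rev. Math. Phys. 27 (2015) 1550013.
\bibitem[CR]{CR} W. Chen and Y. Ruan, A new cohomology theory of orbifold, Comm. Math. Phys. 248 (2004) 1--31.
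\bibitem[DvE]{DvE} C. Daenzer and E. van Erp, T-duality for Langlands dual groups, Adv. Theor. Math. Phys. 18 (2014) 1267--1285.
\bibitem[De]{De} V. Deodhar, On some geometric aspects of Bruhat orderings I, Invent. Math. 79 (1985) 499--511.
\bibitem[FGZ]{FGZ} C. Florentino, \'A. Gonz\'alez-Prieto and A. Zamora, Stringy invariants for abelian character varieties, arXiv:2609.13337.
\bibitem[F]{F} E. Friedlander, Exceptional isogenies and the classifying spaces of simple Lie groups, Ann. of Math. 101 (1975) 510--520.
\bibitem[Go]{Go} W. Goldman, The symplectic nature of fundamental groups of surfaces, Adv. Math. 54 (1984) 200--225.
\bibitem[GWZ1]{GWZ1} M. Groechenig, D. Wyss and P. Ziegler, Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration, Invent. Math. 221 (2020) 505--596.
\bibitem[GWZ2]{GWZ2} M. Groechenig, D. Wyss and P. Ziegler, Geometric stabilisation via $p$-adic integration, J. Amer. Math. Soc. 33 (2020) 807--873.
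\bibitem[H]{H} T. Hausel, Mirror symmetry and Langlands duality in the non-abelian Hodge theory of a curve, in \emph{Geometric methods in algebra and number theory}, Progr. Math. 235 (Birkh\"auser, 2005).
\bibitem[HT]{HT} T. Hausel and M. Thaddeus, Mirror symmetry, Langlands duality, and the Hitchin system, Invent. Math. 153 (2003) 197--229.
\bibitem[I]{I} L. Illusie, Autour du th\'eor\`eme de monodromie locale, Ast\'erisque 223 (1994) 9--57.
\bibitem[KW]{KW} V. Kac and B. Weisfeiler, Coadjoint action of a semi-simple algebraic group and the center of the enveloping algebra in characteristic $p$, Indag. Math. 38 (1976) 136--151.
\bibitem[KNWG]{KNWG} M. Kamgarpour, G. Nam, B. Whitbread and S. Giannini, Counting points on generic character varieties, arXiv:2409.04735.
\bibitem[LS]{LS} E. Letellier and T. Scognamiglio, $\mathrm{PGL}_n(\C)$-character stacks and Langlands duality over finite fields, arXiv:2412.03234.
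\bibitem[LY]{LY} G. Lusztig and Z. Yun, Endoscopy for Hecke categories, character sheaves and representations, Forum Math. Pi 8 (2020) e12.
\bibitem[MS]{MS} D. Maulik and J. Shen, Endoscopic decompositions and the Hausel--Thaddeus conjecture, Forum Math. Pi 9 (2021) e8.
\bibitem[Me]{Me} A. Mellit, Cell decompositions of character varieties, arXiv:1905.10685.
\bibitem[N]{N} B. C. Ng\^o, Le lemme fondamental pour les alg\`ebres de Lie, Publ. Math. IH\'ES 111 (2010) 1--169.
\bibitem[NPW]{NPW} G. A. Niblo, R. Plymen and N. Wright, Poincar\'e duality and Langlands duality for extended affine Weyl groups, arXiv:1711.10281.
\bibitem[R]{R} T. Richarz, Spaces with $\Gm$-action, hyperbolic localization and nearby cycles, J. Algebraic Geom. 28 (2019) 251--289.
\bibitem[SGA7]{SGA7} P. Deligne and N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. 340 (Springer, 1973).
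\bibitem[STZ]{STZ} V. Shende, D. Treumann and E. Zaslow, Legendrian knots and constructible sheaves, Invent. Math. 207 (2017) 1031--1133.
\bibitem[Sp]{Sp} T. A. Springer, \emph{Linear algebraic groups}, second edition (Birkh\"auser, 1998).
\bibitem[Su]{Su} T. Su, The $P=W$ conjecture for reductive groups, arXiv:2611.39492.
\bibitem[Th]{Th} M. Thaddeus, Mirror symmetry, Langlands duality, and commuting elements of Lie groups, Internat. Math. Res. Notices (2001) 1169--1193.
\end{thebibliography}

\end{document}
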